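\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calY}{{\mathcal Y}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Am}{Am}
\DeclareMathOperator{\Br}{Br}
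\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Discriminants of rationally connected fibrations]{Discriminants of rationally connected fibrations and applications to rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study fibrations \(X\to B\), over any field of characteristic zero, whose generic fiber is geometrically rationally connected and of bounded degree. The birational class of the generic fiber determines a discriminant divisor on \(B\). We prove that if this divisor is large, then every Mori fiber space birational to \(X\) is fibered over \(B\). The singular fibers are arbitrary, and the generic fiber need not be birationally rigid.

We deduce a rationality criterion for del Pezzo fibrations over rational bases of any dimension: when the discriminant is large, the total space is rational if and only if the generic fiber is. For fibrations in quadric surfaces or sextic del Pezzo surfaces, the criterion survives multiplication by a projective space of any fixed dimension. We also characterize rationality for conic bundle threefolds whose discriminant has a nonhyperelliptic component of large genus.
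\end{abstract}

\maketitle

\section{Introduction}

Let \(\pi\colon X\to B\) be a dominant morphism of smooth projective varieties over a field \(k\) of characteristic \(0\), with geometrically rationally connected generic fiber \(V\). If \(B\) is rational over \(k\) and \(V\) is rational over \(\kk(B)\), then \(X\) is rational. A general pencil of cubic surfaces in \(\PP^3\) shows that the converse is false, but one expects it to hold once \(\pi\) degenerates along a large enough divisor.

For conic bundles this expectation is confirmed by a theorem of Sarkisov~\cite{Sar82}; see~\cite{BP24} for threefolds over nonclosed fields and~\cite{CKPZ26} for the sharp statement for complex threefolds. For smooth complex threefolds fibered in del Pezzo surfaces of degree at most \(3\), results of this kind go back to Pukhlikov~\cite{Puk98}. They have been extended to certain quotient singularities~\cite{Kry16,AK17,Oka18}. All of these rigidity arguments use that \(V\) has essentially one Mori fiber space structure. This fails for many quadric surfaces without rational points, and it fails badly for a product with a projective space.

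In this paper we remove the rigidity assumption on \(V\), along with all assumptions on singularities. We measure degeneration by a birational invariant of \(V\). If \(\dim V\leq2\), we call a prime divisor on \(B\) \defi{bad} if no variety birational to \(V\) has good reduction there. If \(\dim V\geq3\), we call it bad if the Brauer classes split by \(V\), or the fields needed to define them, ramify there (Definition~\ref{def:Am}).

We say that a reduced divisor \(\Delta\subset B\) is \defi{\(\eps\)-large} if, for some \(0<\delta\leq\eps\), the pair \((B,\delta\Delta)\) is canonical and \(K_B+\delta\Delta\) is pseudoeffective. Here and below, \(0<\eps\leq\frac12\) is rational. On \(\PP^1\) this means that \(\deg\Delta\geq2/\eps\). On \(\PP^r\) it holds if \(\deg\Delta\geq(r+1)\mu/\eps\), where \(\mu\) is the largest multiplicity of a point of \(\Delta\).

\begin{thm}[Follows from Theorem~\ref{thm:Canonical}]\label{thm:Main}
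For all positive integers \(n,d\) there is an \(\eps>0\) with the following property. Let \(\pi\colon X\to B\) be as above, over any field \(k\) of characteristic \(0\), with \(\dim X\leq n\) and \(\dim B>0\). Assume that \(V\) is birational to a projective variety of degree at most \(d\), and that some sum of distinct bad divisors on \(B\) is \(\eps\)-large. Then:
\begin{enumerate}
\item for every Mori fiber space \(X'\to B'\) over \(k\) and every birational map \(X'\dashrightarrow X\), the induced map \(X'\dashrightarrow B\) factors through \(B'\);
\item every birational automorphism of \(X\) descends to one of \(B\); and
\item \(X\) is irrational over \(k\).
\end{enumerate}
\end{thm}

\subsection{Applications to rationality}

Much of the recent progress on geometrically rational threefolds rests on the intermediate Jacobian torsor (IJT) obstruction of Hassett--Tschinkel~\cite{HT21} and Benoist--Wittenberg~\cite{BW23}. Frei, Ji, Sankar, Viray, and Vogt~\cite{FJSVV} computed this obstruction for conic bundles and showed that it does not characterize rationality. Their examples are also quadric surface fibrations over \(\PP^1\). What the torsors miss is a constant Brauer class that obstructs the existence of a section. It is then natural to ask whether the lack of a section is itself an obstruction to rationality. We show that it is when the discriminant is large.

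Let \(V\) be a del Pezzo surface of Picard rank \(1\) over \(\kk(B)\). If \(K_V^2\neq6\), the \defi{discriminant} of \(\pi\) is the reduced branch divisor on \(B\) of the splitting field of \(\Pic\overline V\). For a quadric, this is the branch divisor of the usual discriminant double cover. If \(K_V^2=6\), there are two discriminants. They are the branch divisors of the quadratic and cubic extensions that parametrize the two contractions of \(\overline V\) to \(\PP^2\) and its three pencils of conics.

\begin{thm}\label{thm:dP}
For all \(r\geq1\) and \(m\geq0\) there is an \(\eps>0\) with the following property. Let \(k\) be a field of characteristic \(0\), let \(B\) be \(k\)-rational of dimension \(r\), and let \(V\) be a del Pezzo surface of Picard rank \(1\). Assume that each discriminant of \(\pi\) is \(\eps\)-large.
\begin{enumerate}
\item \(X\) is rational over \(k\) if and only if \(V\) is rational over \(\kk(B)\), that is, if and only if \(K_V^2\geq5\) and \(\pi\) has a rational section.
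\item If \(K_V^2\geq5\) and \(\pi\) has no rational section, then \(X\times\PP^m\) is irrational over \(k\).
\end{enumerate}
\end{thm}

In particular, there is an absolute constant \(N\) such that part (1) applies to every threefold del Pezzo fibration over \(\PP^1_k\) whose discriminants have degree at least \(N\). Part (2) applies where the intermediate Jacobian gives no information, as in the following example.

\begin{example}\label{ex:Real}
Let \(p\in\RR[t]\) be separable, and let \(X\) be the threefold \(x^2+y^2+z^2=p(t)\). If \(p\) takes a negative value, then the projection to the \(t\)-line has no section. Its discriminant contains the roots of \(p\). Hence \(X\times\PP^m\) is irrational over \(\RR\) as soon as \(\deg p\) is large in terms of \(m\).
\end{example}

When \(p\) has a single real root, these are the threefolds of Colliot-Th\'el\`ene and Pirutka~\cite{CTP24}. Their real loci are connected and their IJT obstructions vanish, and their rationality over \(\RR\) was left open in~\cite{BP24}.

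For conic bundles we obtain the following criterion. The ramification curve may be singular or reducible, and its double cover may be geometrically split.

\begin{thm}\label{thm:Conic}
There is an integer \(N\) with the following property. Let \(X\to W\) be a conic bundle over a geometrically rational surface, over a field \(k\) of characteristic \(0\). Assume that the curve along which the generic conic ramifies has a geometric component whose normalization is nonhyperelliptic of genus at least \(N\). Then \(X\) is \(k\)-rational if and only if \(\kk(W)\) is the function field of a smooth projective curve of genus \(0\) over a subfield \(k(t)\) on which the conic ramifies at exactly three geometric points.
\end{thm}

The constants in these theorems come from Birkar's boundedness of Fano varieties and a compactness argument, and they are not explicit. In particular, our results do not decide any given example of small degree, such as~\cite[Example 1.5]{FJSVV}.

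\subsection{Outline}
In Section~\ref{sec:Reduction} we show that bad divisors can be controlled one step at a time in a tower of fibrations. The rest of the argument uses only this property. In Section~\ref{sec:Bounded} we study sequences of fibrations in which both the fiber and its bad divisor have bounded degree, and we connect any two such fibrations by a chain of others. In Section~\ref{sec:Canonical} we prove that all maximal towers of such fibrations end at the same base, and we deduce Theorem~\ref{thm:Main}. Theorems~\ref{thm:dP} and~\ref{thm:Conic} are proved in Section~\ref{sec:Proofs}. Section~\ref{sec:Context} discusses the hypotheses and the sources of the method.

\section{Notation and Conventions}\label{sec:Notation}

All fields have characteristic \(0\), and varieties are geometrically integral. We write \(\kk(Z)\) for the function field of an integral scheme \(Z\), and \(\overline Z\) for the base change of a variety \(Z\) to an algebraic closure. A pair is \defi{\(\frac12\)-lc} if all its log discrepancies are at least \(\frac12\). A simple normal crossing (snc) pair with coefficients at most \(\frac12\) is both canonical and \(\frac12\)-lc. A divisor on a smooth scheme over a base is \defi{relatively snc} if all intersections of its components are smooth over the base, of the expected codimension. Mori fiber spaces have terminal singularities.

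For a \(\Q\)-divisor \(D\) with an effective multiple on a normal projective variety \(W\), the \defi{Iitaka field} \(I(D)\subset\kk(W)\) is generated over the ground field by the ratios of sections of multiples of \(D\). It equals \(\kk(W)\) if and only if \(D\) is big.

Let \(K\) be the function field of a variety over \(k\). A \defi{base} of \(K\) is a field \(k\subset F\subset K\) such that \(K\) is the function field of a smooth projective geometrically rationally connected \(F\)-variety. We allow \(F=K\). Bases are algebraically closed in \(K\). If \(F\) is a base, then every base of \(F\) is a base of \(K\) by~\cite{GHS03}; conversely, a base of \(K\) contained in \(F\) is a base of \(F\). A \defi{divisorial valuation} of \(F\) is the valuation of a prime divisor on a normal \(k\)-variety with function field \(F\). We identify prime divisors with their valuations.

We use the following results.

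\begin{thm}[{\cite[Theorem 1.2, Corollaries 1.1.5, 1.1.7, and 3.9.2]{BCHM}}]\label{thm:BCHM}
Work over an algebraically closed field.
\begin{enumerate}
\item Let \((W,\Theta)\) be a projective klt pair with \(\Theta\) big. If \(K_W+\Theta\) is pseudoeffective, then it has a minimal model. If it is nef, then it is semiample.
\item Let \((W,\Theta)\) be a projective snc klt pair with rational coefficients such that \(K_W+\Theta\) is not pseudoeffective. The pseudoeffective threshold of an ample divisor is rational. For big semiample \(\Q\)-divisors \(A_1,A_2\), the set of \((x,y)\in[0,2]^2\) with \(K_W+\Theta+xA_1+yA_2\) pseudoeffective is a finite union of rational polytopes, on the relative interior of each of which the ample model is constant.
\end{enumerate}
\end{thm}

\noindent To obtain the last statement from loc.\ cit., write each \(A_j\) as an ample divisor plus a small effective one, and note that \(x+y\) is bounded away from \(0\) on this set.

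\begin{thm}[{\cite[Theorem 1.1, Corollary 1.2]{Bir21}, \cite[Lemma 2.24]{Bir19}}]\label{thm:BAB}
Work over an algebraically closed field and fix \(n\). The projective varieties \(G\) of dimension at most \(n\) that carry a big boundary \(\Theta\) with \((G,\Theta)\) \(\frac12\)-lc and \(K_G+\Theta\sim_\Q0\) form a bounded family. There is an \(m\geq2\), depending only on \(n\), such that \(-mK_G\) is very ample of bounded degree for every \(\frac12\)-lc Fano variety \(G\) of dimension at most \(n\).
\end{thm}

\noindent The bounds do not depend on the field, by the Lefschetz principle. The varieties in this theorem are of Fano type, so their resolutions are rationally connected~\cite{Zha06}.

A \defi{Mori surface} over a field \(F\) is a smooth projective geometrically rational surface that is either a del Pezzo surface of Picard rank \(1\) or a conic bundle of Picard rank \(2\).

\begin{thm}[{\cite{Isk79}, \cite[Theorem 2.6 and Section 4]{Isk96}}]\label{thm:Isk}\hfill
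\begin{enumerate}
\item Every smooth projective geometrically rational surface over \(F\) has a birational morphism to a Mori surface.
\item A Mori surface \(V\) is \(F\)-rational if and only if \(K_V^2\geq5\) and \(V(F)\neq\emptyset\). If \(K_V^2=5\), then \(V(F)\neq\emptyset\).
\item A birational map from a Mori surface with \(K^2\leq4\) to another Mori surface is a composition of links between Mori surfaces with \(K^2\leq 4\). Each link joins isomorphic surfaces, or is an elementary transformation of conic bundles, or is the blow-up of a rational point on a quartic del Pezzo surface, or is the inverse of such a blow-up.
\end{enumerate}
\end{thm}

\section{Good reduction in towers}\label{sec:Reduction}

\begin{defn}\label{def:Datum}
A \defi{ramification datum} for \(K/k\) assigns to each base \(F\) a set of divisorial valuations of \(F\), called \defi{bad}, subject to two conditions.
\begin{enumerate}
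\item No valuation of \(K\) is bad.
\item\label{ax:Tower} Let \(F'\subset F\) be bases and let \(v\) be a divisorial valuation of \(F'\). Suppose that \(F\) is the function field of a smooth projective \(\OO_v\)-scheme \(\calY\), and that some relatively snc divisor \(\calD\subset\calY\) contains every bad prime divisor of \(\calY\). Then \(v\) is not bad.
\end{enumerate}
\end{defn}

Note that in~\eqref{ax:Tower} the special fiber of \(\calY\) is required not to be bad. Taking \(F=K\) and using generic smoothness, we see that a normal model of a base has only finitely many bad prime divisors. We call their sum \defi{the bad divisor} of the model.

The goal of this section is to show that the bad divisors of the introduction form a ramification datum.

\subsection{Brauer classes split by a fibration}

For a base \(F\) and a finite extension \(E/F\), put
\[
\Am(E):=\ker\bigl(\Br E\to\Br(K\otimes_FE)\bigr).
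\]
This is the Amitsur subgroup of \(V_E\), for any smooth projective model \(V\) of \(K/F\); see~\cite{Lie17}. For a smooth projective variety \(Y\) over a field \(L\) with absolute Galois group \(G_L\), we have the exact sequence
\begin{equation}\label{eq:HS}
(\Pic\overline Y)^{G_L}\xrightarrow{\ \partial\ }\Br L\to\ker(\Br Y\to\Br\overline Y)\to\HH^1(G_L,\Pic\overline Y).
\end{equation}
Thus \(\Am(E)=\partial\bigl((\Pic\overline V)^{G_E}\bigr)\).

For a divisorial valuation \(v\) of \(F\), let \(E^v\) be the largest subextension of \(E/F\) that is unramified at every place above \(v\).

\begin{defn}\label{def:Am}
The valuation \(v\) is \defi{Amitsur-unramified} if, for every finite extension \(E/F\), each class in \(\Am(E)\) is the restriction of a class in \(\Am(E^v)\) that is unramified at every place above \(v\). Otherwise \(v\) is \defi{Amitsur-ramified}.
\end{defn}

\begin{prop}\label{prop:Am}
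The Amitsur-ramified valuations form a ramification datum.
\end{prop}

\begin{proof}
The first condition is clear. Let \(F'\subset F\), \(v\), \(\calY\), and \(\calD\) be as in Definition~\ref{def:Datum}\eqref{ax:Tower}. Let \(Y\) be the generic fiber of \(\calY\), and let \(w\) be the valuation of its special fiber, which is geometrically integral. Let \(\Omega\subset\overline{F'}\) be the maximal extension of \(F'\) that is unramified at every place above \(v\).

Fix a finite extension \(E/F'\) inside \(\overline{F'}\) and a class \(\xi\in\Am(E)\). Put \(E_0:=E^v=E\cap\Omega\). As \(\Omega/F'\) is Galois, \(E\) and \(\Omega\) are linearly disjoint over \(E_0\).

\smallskip\noindent\textbf{Step 1: descent over \(F\).}
Since \(F/F'\) is regular, the intermediate fields of \(FE/F\) are the fields \(FE'\) with \(F'\subset E'\subset E\). Such a field is unramified above \(w\) if and only if \(E'\) is unramified above \(v\). Hence \((FE)^w=FE_0\). As \(w\) is Amitsur-unramified, there is a class \(\beta\in\Am(FE_0)\), unramified above \(w\), with \(\beta_{FE}=\xi_{FE}\).

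Let \((\calY_0,\calD_0)\) be the base change of \((\calY,\calD)\) to the integral closure of \(\OO_v\) in \(E_0\). The map \(\calY_0\to\calY\) is \'etale. Therefore Definition~\ref{def:Am}, applied to \(FE_0/F\) at each prime divisor of \(\calY\) outside \(\calD\), shows that \(\beta\) is unramified at every prime divisor of \(\calY_0\) outside \(\calD_0\).

\smallskip\noindent\textbf{Step 2: \(\beta\) is unramified along \(\calD_0\).}
Let \(D\) be a component of \(\calD_0\), and let \(\chi\in\HH^1(\kk(D),\Q/\Z)\) be the residue of \(\beta\). A generic point \(z\) of the special fiber of \(D\) has codimension \(2\) in \(\calY_0\) and lies on no other component of \(\calD_0\). The second residues of \(\beta\) at \(z\) sum to zero~\cite[Section 1]{Kat86}, and \(D\) is regular. So \(\chi\) is unramified at \(z\).

Let \(M\) be the algebraic closure of \(E_0\) in \(\kk(D)\). Since \(D\) is smooth and proper over \(\OO_v\), we may embed \(M\) in \(\Omega\) over \(E_0\). Then \(\kk(D)\otimes_{E_0}E=\kk(D)\otimes_MME\) is a field. It kills \(\chi\), because \(\beta_{FE}\) is constant. The cyclic extension defined by \(\chi\) is therefore \(\kk(D)\otimes_MM'\) for some field \(M\subset M'\subset ME\). This extension is unramified at all the points \(z\), and every place of \(M\) above \(v\) lies under such a point. Thus \(M'\subset ME\cap\Omega=M\), and \(\chi=0\).

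\smallskip\noindent\textbf{Step 3: \(\beta\) is constant.}
By Step 2 and purity, \(\beta\in\Br Y_{E_0}\), and \(\beta\) vanishes on \(\overline Y\). Since \(\overline Y\) is rationally connected, \(P:=\Pic\overline Y\) is a lattice and embeds in \(\HH^2(\overline Y,\Z_\ell(1))\). By smooth and proper base change, the Galois action on \(P\) factors through \(\Gal(\Omega/F')\). The groups \(G_E\) and \(G_{E_0}\) have the same image there. Hence \(P^{G_{E_0}}=P^{G_E}\), and restriction \(\HH^1(G_{E_0},P)\to\HH^1(G_E,P)\) is bijective.

As \(\beta_{FE}\) is constant, \eqref{eq:HS} shows that \(\beta\) is the pullback of a class \(\xi_0\in\Br E_0\). Moreover \(\xi-(\xi_0)_E\in\partial(P^{G_E})\). After changing \(\xi_0\) by an element of \(\partial(P^{G_{E_0}})\), we have \((\xi_0)_E=\xi\). The class \(\xi_0\) lies in \(\Am(E_0)\) because \(\beta\in\Am(FE_0)\). It is unramified above \(v\) because \(\beta\) is unramified above \(w\) and the special fiber is geometrically integral.
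\end{proof}

\subsection{Fibrations in curves and surfaces}

We say that \(K/F\) has \defi{good reduction} at \(v\) if \(K\) is the function field of a smooth projective \(\OO_v\)-scheme. By Proposition~\ref{prop:Am}, such a \(v\) is Amitsur-unramified. A conic has good reduction at \(v\) if and only if its Brauer class is unramified at \(v\).

\begin{lemma}\label{lem:Conic}
Let \(\calY\) be a smooth projective curve over \(\OO_v\) with function field \(F\), and let \(\calD\subset\calY\) be a divisor that is \'etale over \(\OO_v\). Let \(Q\) be a conic over \(F\) with good reduction at every prime divisor of \(\calY\) outside \(\calD\). Then \(\kk(Q)\) is the function field of a smooth projective \(\OO_v\)-scheme.
\end{lemma}

\begin{proof}
Let \(q\) be a ternary form defining \(Q\). At a prime divisor of \(\calY\) with uniformizer \(\varpi\), the form \(q\) is similar to \(\langle a,b,c\rangle\) or to \(\langle a,b,c\varpi\rangle\) with \(a,b,c\) units. We may take the first shape at every prime divisor outside \(\calD\), and at all but finitely many prime divisors no change of basis or scaling is needed. These local lattices and scalars define a reflexive sheaf of rank \(3\) on \(\calY\), with a quadratic form valued in a line bundle. The sheaf is locally free, because \(\calY\) is regular of dimension \(2\).

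The discriminant of this form is a reduced divisor contained in \(\calD\), so it stays reduced on each geometric fiber of \(\calY\to\Spec\OO_v\). A conic bundle over a smooth curve with reduced discriminant is a smooth surface. Hence the conic bundle defined by the form is smooth over \(\OO_v\).
\end{proof}

\begin{cor}\label{cor:Datum}
Call a divisorial valuation \(v\) of a base \(F\) bad if either
\begin{enumerate}
\item \(\trdeg(K/F)\leq2\) and \(K/F\) does not have good reduction at \(v\), or
\item \(\trdeg(K/F)\geq3\) and \(v\) is Amitsur-ramified.
\end{enumerate}
This defines a ramification datum, and every Amitsur-ramified valuation is bad.
\end{cor}

\begin{proof}
The last claim was noted above. With Proposition~\ref{prop:Am}, it gives Definition~\ref{def:Datum}\eqref{ax:Tower} when \(\trdeg(K/F')\geq3\). When \(\trdeg(K/F')\leq2\), the condition is a tautology if \(F=K\) or \(F=F'\), and otherwise it is Lemma~\ref{lem:Conic}.
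\end{proof}

\section{Bounded sequences of fibrations}\label{sec:Bounded}

Suppose that \(K/k\) is equipped with a ramification datum. For bases \(F'\subset F\), let \(\deg(F/F')\) be the least \(d\) such that \(F\) is the function field of a normal projective variety \(Y\subset\PP^d_{F'}\) for which both \(Y\) and its bad divisor have degree at most \(d\).

A bound on \(\deg(F/F')\) and \(\deg(F'/F'')\) does not give a bound on \(\deg(F/F'')\), so we will have to work with towers. To avoid keeping track of constants, we use sequences.

\subsection{Ultraproducts}\label{sec:Ultra}

Fix a nonprincipal ultrafilter on the positive integers. ``Almost all \(i\)'' refers to this ultrafilter. We identify sequences that agree for almost all \(i\), and ``bounded'' means bounded by one constant for almost all \(i\).

Let \(L_i\) be fields with ultraproduct \(L^*\). Reduced equidimensional subschemes \(Y_i\subset\PP^d_{L_i}\) of bounded degree have finitely many Hilbert polynomials, so they define a subscheme \(Y^*\subset\PP^d_{L^*}\). Conversely, a finite collection of schemes of finite type, morphisms, and sheaves over \(L^*\) is defined over a finitely generated \(\Q\)-algebra \(R\subset L^*\). The inclusion lifts to homomorphisms \(R\to L_i\) for almost all \(i\), and almost all of the resulting points of \(\Spec R\) lie in any given dense open set. So the collection \defi{specializes} to a bounded sequence of collections over the \(L_i\). A constructible property holds over \(L^*\) if and only if it holds for almost all \(i\).

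For the rest of this section, fix a sequence of extensions \(K_i/k_i\) of bounded transcendence degree, each with a ramification datum. The letters \(F,F',\dots\) now denote sequences of bases. We write
\[
F\succeq F'\quad\text{if \(F'_i\subset F_i\) for almost all \(i\) and \(\deg(F_i/F'_i)\) is bounded,}
\]
and \(F\succ F'\) if in addition \(F\neq F'\).

Suppose that \(F\succ F'\). By resolving singularities over the ultraproduct and specializing, we may choose the bounded models \(Y_i\) of \(F_i/F_i'\) to be smooth, with snc bad divisors \(\Delta_i\). Rational connectedness is deformation invariant, so \(Y^*\) is geometrically rationally connected, of positive dimension. Specializing a free rational curve on it, we find that for every sufficiently small fixed \(\eps>0\),
\begin{equation}\label{eq:NotPsef}
K_{Y^*}+\eps\Delta^*\ \text{ and almost all }\ K_{Y_i}+\eps\Delta_i\ \text{ are not pseudoeffective.}
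\end{equation}

\subsection{Factoring a bounded fibration}

The next lemma is where Definition~\ref{def:Datum}\eqref{ax:Tower} is used.

\begin{lemma}\label{lem:Factor}
Let \(F''\subset F'\subset F\) be sequences of bases. Let \(Y_i\subset\PP^d_{F''_i}\) be normal models of \(F_i\) such that \(Y_i\) and its bad divisor have bounded degree. Suppose that \(F'_i\) is the function field of the image of a rational map \(g_i\colon Y_i\dashrightarrow\PP^d_{F_i''}\) whose graph has bounded degree. Then \(F\succeq F'\succeq F''\).
\end{lemma}

\begin{proof}
Over the ultraproduct of the \(F''_i\), choose a smooth projective model \(Z\) of the image of \(g^*\). Choose a resolution \(\widetilde Y\to Y^*\) with a morphism to \(Z\), and an snc divisor \(D\subset\widetilde Y\) containing the exceptional divisors and the strict transform of the ultraproduct of the bad divisors. Over some dense open \(U\subset Z\), the morphism \(\widetilde Y\to Z\) is smooth and \(D\) is relatively snc.

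Now specialize. Every bad prime divisor of \(\widetilde Y_i\) lies in \(D_i\). The generic fibers of \((\widetilde Y_i,D_i)\to Z_i\) have bounded degree, so \(F\succeq F'\). By Definition~\ref{def:Datum}\eqref{ax:Tower}, every bad prime divisor of \(Z_i\) lies in \(Z_i-U_i\), so \(F'\succeq F''\).
\end{proof}

We will apply this to contractions of varieties of Fano type. Over algebraically closed fields, statements close to the following appear in~\cite{HX15,CLZ25,HQZ25}. We include a proof because we need the embeddings over the ground field.

\begin{lemma}\label{lem:Fano}
Fix \(n\) and \(\eps>0\). For each \(i\), let \(G_i\) be a normal projective variety of dimension at most \(n\) over a field \(L_i\). Let \(\Delta_i\) be a reduced divisor and \(A_i\) a big effective \(\Q\)-divisor on \(G_i\) such that \((G_i,\eps\Delta_i+A_i)\) is \(\frac12\)-lc and \(K_{G_i}+\eps\Delta_i+A_i\sim_\Q0\). Let \(g_i\colon G_i\to Z_i\) be a contraction onto a normal projective \(L_i\)-variety. Then there are projective embeddings over \(L_i\) in which \(G_i\), \(\Delta_i\), and the graph of \(g_i\) have bounded degree.
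\end{lemma}

\begin{proof}
By Theorem~\ref{thm:BAB}, the \(\overline G_i\) are bounded. They define a variety \(G^*\) over the ultraproduct of the \(\overline L_i\), which is algebraically closed.

We claim that \(G^*\) is of Fano type. The anticanonical model of a small \(\Q\)-factorialization of \(\overline G_i\) is crepant for the given Calabi--Yau pair, so it is a \(\frac12\)-lc Fano variety. With \(m\) as in Theorem~\ref{thm:BAB}, take a general member of \(|-mK|\) on this model. It pulls back crepantly to a divisor \(M_i\in|-mK_{\overline G_i}|\) such that \((\overline G_i,\frac1mM_i)\) is klt and \(|M_i|\) defines a birational map. The \(M_i\) have bounded degree and these conditions are constructible, so they hold for \((G^*,M^*)\). This proves the claim. In particular, the nef cone of \(G^*\) is spanned by finitely many semiample classes and is cut out by finitely many curves.

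All the varieties in question have \(\HH^1(\OO)=\HH^2(\OO)=0\). Over \(\C\), their Picard groups are thus their groups \(\HH^2(-,\Z)\). In any family, these form a local system over a dense open subset of the base. So specialization identifies \(\Pic G^*\) with \(\Pic\overline G_i\) for almost all \(i\). Specializing the semiample classes and the curves above, we see that it also identifies the nef cones.

Let \(H_i\) be the sum of the primitive generators of the extremal rays of the nef cone of \(\overline G_i\). Let \(H'_i\) be the sum of those generators that vanish on the curves contracted by \(g_i\). Both classes are Galois invariant. There are finitely many faces, so for almost all \(i\) they are the specializations of two fixed classes on \(G^*\). Hence a fixed multiple of \(H_i\) is very ample, a fixed multiple of \(H'_i\) defines \(g_i\), and their intersection numbers are bounded.

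If a Galois-invariant class has \(h^0=h>0\), then \(h\) times this class comes from a line bundle over the ground field. We therefore get the embeddings over \(L_i\) by passing to another fixed multiple. Finally, with \(e=\dim G_i\), we have \(\eps\Delta_i\cdot H_i^{e-1}\leq-K_{G_i}\cdot H_i^{e-1}\), which is bounded.
\end{proof}

\subsection{Connecting two bounded fibrations}

\begin{prop}\label{prop:Chain}
Suppose that \(F\succ F^{(1)}\) and \(F\succ F^{(2)}\). Then for almost all \(i\) there is a finite list of bases \(E_{i,0},\dots,E_{i,r_i}\) with the following properties. For a sequence \(j=(j_i)\) with \(0\leq j_i\leq r_i\), write \(E_j\) for the sequence \((E_{i,j_i})\).
\begin{enumerate}
\item\label{part:Ends} \(E_0\succeq F^{(1)}\) and \(E_r\succeq F^{(2)}\).
\item\label{part:Below} \(F\succ E_j\) for every \(j\).
\item\label{part:Next} If \(j_i<r_i\) for almost all \(i\), then \(E_j\succeq E_{j+1}\) or \(E_{j+1}\succeq E_j\).
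\end{enumerate}
\end{prop}

The lengths \(r_i\) need not be bounded.

\begin{proof}
For \(\nu=1,2\), choose bounded smooth models \(Y^{(\nu)}_i\subset\PP^d\) of \(F_i/F^{(\nu)}_i\) with snc bad divisors \(\Delta_i^{(\nu)}\). Let \(H\) denote the hyperplane class. Fix a rational \(0<\eps\leq\frac12\) such that~\eqref{eq:NotPsef} holds for both sequences.

\smallskip\noindent\textbf{Step 1: the two ends.}
On the ultraproduct of the \(Y_i^{(\nu)}\), let \(a_\nu>0\) be the least number for which \(K+\eps\Delta+a_\nu H\) is pseudoeffective. By Theorem~\ref{thm:BCHM}, \(a_\nu\) is rational, and over an algebraically closed extension this divisor has a minimal model on which it is semiample and not big. We specialize this model, a common resolution, and the semiample fibration. For almost all \(i\), it follows that
\[
D_i^{(\nu)}:=K_{Y_i^{(\nu)}}+\eps\Delta_i^{(\nu)}+a_\nu H
\]
has an effective multiple and is not big, and that a fixed multiple of it defines its Iitaka field. The graph of the corresponding rational map has bounded degree.

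Now fix \(i\) and drop it from the notation. Choose projective \(k\)-models \(B_\nu\) of \(F^{(\nu)}\) with very ample divisors \(L_\nu\). Choose a smooth projective \(k\)-model \(W\) of \(F\) that dominates the closures of the \(Y^{(\nu)}\) in \(\PP^d\times B_\nu\) and whose bad divisor \(\Delta\) is snc. For an integer \(c>0\), let \(A_\nu\) be the pullback to \(W\) of \(a_\nu H+cL_\nu\). It is big and semiample. Put
\[
D(x,y):=K_W+\eps\Delta+xA_1+yA_2.
\]
The pair \((Y^{(1)},\eps\Delta^{(1)})\) is canonical. So on the generic fiber of \(W\to B_1\), the divisor \(D(1,0)\) is the pullback of \(D^{(1)}\) plus an effective exceptional divisor. This gives \(I(D(1,0))\subset I(D^{(1)})\). Equality holds for \(c\) large, by global generation of a twist of the direct image on \(B_1\) of one multiple of \(K_W+\eps\Delta+a_1H\). The same applies to \(\nu=2\). So we may choose \(c\), depending on \(i\), such that \(D(1,0)\) and \(D(0,1)\) have effective multiples and
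\begin{equation}\label{eq:Ends}
I(D(1,0))=I(D^{(1)})\neq F,\qquad I(D(0,1))=I(D^{(2)})\neq F.
\end{equation}

\smallskip\noindent\textbf{Step 2: the list.}
Let \(\calE\subset[0,2]^2\) be the convex set on which \(D(x,y)\) is pseudoeffective. Since \(A_1\) is big and \(D(1,0)\) is not, \((x,0)\notin\calE\) for \(x<1\). Likewise \((0,y)\notin\calE\) for \(y<1\). By Theorem~\ref{thm:BCHM}, the part of the boundary of \(\calE\) that faces the origin is a rational polygonal path from \((1,0)\) to \((0,1)\). The divisors on this path are not big, and those in the interior of \(\calE\) are big.

Subdivide the path into finitely many rational segments, each lying on a side of a two-dimensional polygon from Theorem~\ref{thm:BCHM}. Let \(E_0,\dots,E_r\) be the Iitaka fields of the endpoints and midpoints of the segments, taken in order along the path.

Consider one segment, with midpoint \(D_{\mathrm{mid}}\) and an endpoint \(D_{\mathrm{end}}=D(x,y)\). Let \(\phi\colon W\dashrightarrow W'\) be the ample model for the interior of the adjacent polygon. It is a birational contraction. It is defined over \(k\), being the Proj of a section ring. For \(D\) in that interior, \(\phi_*D\) is ample, and on a common resolution the pullback of \(D\) exceeds that of \(\phi_*D\) by an effective divisor that is exceptional over \(W'\). The polygon spans the plane. Hence for rational \(D\) in its closure, \(\phi_*D\) is \(\Q\)-Cartier and nef, and the same comparison holds.

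Choose a general effective \(A\sim_\Q xA_1+yA_2\) such that \(\eps\Delta+A\) is snc with coefficients at most \(\frac12\). The comparison shows that \((W',\eps\phi_*\Delta+\phi_*A)\) is \(\frac12\)-lc. So \(\phi_*D_{\mathrm{end}}\) is semiample. It defines a contraction \(W'\to Z_{\mathrm{end}}\) with \(\kk(Z_{\mathrm{end}})=I(D_{\mathrm{end}})\). Its generic fiber \(G\), with the restrictions of \(\phi_*\Delta\) and \(\phi_*A\), satisfies the hypotheses of Lemma~\ref{lem:Fano}. In particular \(I(D_{\mathrm{end}})\) is a base. Since \(\phi\) extracts no divisor, the bad divisor of \(G\) is \(\phi_*\Delta|_G\).

The same reasoning applies to \(D_{\mathrm{mid}}\), giving a contraction \(W'\to Z_{\mathrm{mid}}\). As \(\phi_*D_{\mathrm{mid}}\) is the average of \(\phi_*D_{\mathrm{end}}\) and another semiample divisor, we have a factorization
\[
W'\to Z_{\mathrm{mid}}\to Z_{\mathrm{end}}.
\]
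So \(I(D_{\mathrm{mid}})\) is a base, and it is the function field of the target of a contraction of \(G\).

\smallskip\noindent\textbf{Step 3: boundedness.}
Let \(i\) vary again, and choose any segment and any endpoint of it for each \(i\). Since \(\eps\) does not depend on \(i\), Lemmas~\ref{lem:Fano} and~\ref{lem:Factor} give
\[
F\succ I(D_{\mathrm{end}})\quad\text{and}\quad F\succ I(D_{\mathrm{mid}})\succeq I(D_{\mathrm{end}}).
\]
This proves~\eqref{part:Below} and~\eqref{part:Next}. Part~\eqref{part:Ends} follows from~\eqref{eq:Ends} and Lemma~\ref{lem:Factor}, applied to the maps on \(Y_i^{(\nu)}\) from Step 1.
\end{proof}

\section{The canonical base}\label{sec:Canonical}

Let \(K/k\) be equipped with a ramification datum. A base \(F\) has \defi{height} at most \(d\) if there is a tower of bases \(K=F_0\supset F_1\supset\dots\supset F_s=F\) with \(\deg(F_{l-1}/F_l)\leq d\) for all \(l\). Our precise result is the following.

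\begin{thm}\label{thm:Canonical}
For all positive integers \(n,d\) there is an \(\eps>0\) with the following property. Let \(K/k\) have transcendence degree at most \(n\) and be equipped with any ramification datum. Let \(F\) and \(F'\) be bases of height at most \(d\). Suppose that, on some smooth projective \(k\)-model of \(F\), a sum of distinct bad prime divisors is \(\eps\)-large. Then \(F\subset F'\).
\end{thm}

\subsection{Uniqueness of minimal descendants}

We return to the sequences of Section~\ref{sec:Bounded}. Call \(F'\) a \defi{descendant} of \(F\) if there is a finite chain \(F\succeq\dots\succeq F'\). Call \(F\) \defi{minimal} if it has no descendant other than itself. A relation \(F\succ F'\) lowers the transcendence degree, so every \(F\) has a minimal descendant.

\begin{prop}\label{prop:Unique}
Every sequence of bases \(F\) has exactly one minimal descendant \(c(F)\).
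\end{prop}

The lists in Proposition~\ref{prop:Chain} have unbounded length, so we cannot simply carry a bound from one end to the other. We get around this by changing the ground field. If \(C\) is a base of \(K/k\), then the bases containing \(C\) and the bad valuations trivial on \(C\) form a ramification datum for \(K/C\). The numbers \(\deg(F/F')\) for \(F\supset F'\supset C\) are the same for both data.

\begin{proof}
We use induction on \(\trdeg(F/k)\), for all sequences of ground fields and data at once. There is nothing to prove if \(F\) is minimal. By induction, \(c\) is defined on all sequences of smaller transcendence degree, and for these \(E\succeq E'\) implies \(c(E)=c(E')\). It suffices to prove that \(c(F^{(1)})=c(F^{(2)})\) whenever \(F\succ F^{(1)}\) and \(F\succ F^{(2)}\).

This is clear if both sides equal \(k\). So we may assume that \(C:=c(F^{(1)})\neq k\). Then \(\trdeg(F/C)<\trdeg(F/k)\). Take the lists of Proposition~\ref{prop:Chain}. We have \(C\subset F^{(1)}\subset E_0\). For each \(i\), let \(j_i\) be the largest index with \(C_i\subset E_{i,j_i}\).

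We claim that \(c(E_j)=C\). Work over the ground fields \(C_i\). There \(C\) is a minimal descendant of \(F\), and by induction it is the only one. Since \(F\succ E_j\supset C\), any minimal descendant of \(E_j\) over \(C\) is also one of \(F\), and so equals \(C\). Thus \(C\) is a descendant of \(E_j\). As \(C\) is minimal over \(k\), the claim follows.

If \(j_i<r_i\) for almost all \(i\), then Proposition~\ref{prop:Chain}\eqref{part:Next} gives \(c(E_{j+1})=c(E_j)=C\). Then \(C\subset E_{j+1}\), contrary to the choice of \(j\). Hence \(j=r\), and \(C=c(E_r)=c(F^{(2)})\).
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:Canonical} and~\ref{thm:Main}}

\begin{proof}[Proof of Theorem~\ref{thm:Canonical}]
If the theorem fails, then for each \(i\geq 2\) there is a counterexample \((K_i/k_i,F_i,F'_i)\) with \(\eps=1/i\). Thus \(F_i\not\subset F'_i\), and \(F_i\) has a smooth projective model \(B_i\) with a sum of distinct bad prime divisors \(\Gamma_i\) such that \((B_i,\delta_i\Gamma_i)\) is canonical and \(K_{B_i}+\delta_i\Gamma_i\) is pseudoeffective, for some \(\delta_i\leq1/i\).

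We claim that \(F\) is minimal. Suppose that \(F\succ F''\), and let \((Y_i,\Delta_i)\) be models of \(F_i/F''_i\) as in~\eqref{eq:NotPsef}. Choose a smooth projective \(W_i\) with a birational morphism to \(B_i\) and a morphism to a model of \(F''_i\) whose generic fiber maps birationally onto \(Y_i\). Let \(\Gamma'_i\subset W_i\) be the strict transform of \(\Gamma_i\). Since the pair on \(B_i\) is canonical, \(K_{W_i}+\delta_i\Gamma'_i\) is pseudoeffective. Restrict this divisor to the generic fiber and push it forward to \(Y_i\). The components of \(\Gamma_i'\) are bad, so we find that \(K_{Y_i}+\delta_i\Delta_i\) is pseudoeffective. As \(\delta_i\to0\), this contradicts~\eqref{eq:NotPsef}.

By the bound on the heights, \(F\) and \(F'\) are descendants of \(K\). Proposition~\ref{prop:Unique} now gives \(F=c(K)=c(F')\subset F'\), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
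Give \(K=\kk(X)\) the datum of Corollary~\ref{cor:Datum}, and put \(F=\kk(B)\). No valuation of \(K\) is bad, and normalization preserves boundedness. So \(\deg(K/F)\) and \(\deg(K/\sigma F)\) are bounded in terms of \(n\) and \(d\), for every \(k\)-automorphism \(\sigma\) of \(K\). The generic fiber of a Mori fiber space \(X'\to B'\) is a terminal Fano variety. By Theorem~\ref{thm:BAB}, \(\kk(B')\) is therefore a base with \(\deg(K/\kk(B'))\) bounded in terms of \(n\).

For \(\eps\) small, Theorem~\ref{thm:Canonical} gives \(F\subset\kk(B')\), which is (1). It also gives \(F\subset\sigma F\) for all \(\sigma\), which implies (2). Part (3) is (1) applied to \(\PP^{\dim X}_k\to\Spec k\).
\end{proof}

\section{Proofs of Theorems~\ref{thm:dP} and~\ref{thm:Conic}}\label{sec:Proofs}

In this section, ``bad'' refers to the datum of Corollary~\ref{cor:Datum}. We first show that the discriminant of an irrational surface cannot be removed by changing its model.

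\begin{prop}\label{prop:Bad}
Let \(V\) be a Mori surface over a base \(F\) with \(\kk(V)=K\), and assume that \(V\) is not \(F\)-rational.
\begin{enumerate}
\item\label{part:Low} If \(K_V^2\leq4\), then every divisorial valuation that ramifies in the splitting field of \(\Pic\overline V\) is bad.
\item\label{part:Eight} If \(K_V^2=8\) and \(V\) has Picard rank \(1\), then every such valuation is Amitsur-ramified.
\item\label{part:Six} If \(K_V^2=6\) and \(V\) has Picard rank \(1\), let \(E_2\) and \(E_3\) be the associated quadratic and cubic extensions of \(F\). For at least one \(l\in\{2,3\}\), every divisorial valuation that ramifies in \(E_l\) is Amitsur-ramified.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{\eqref{part:Low}:} None of the links in Theorem~\ref{thm:Isk}(3) changes the splitting field of the Picard module. This is clear for the blow-up of a rational point. For a conic bundle with singular fibers, this field is the field of definition of the components of those fibers, and elementary transformations preserve it. Any smooth projective model \(V'\) of \(K/F\) maps birationally onto a Mori surface, so its splitting field contains that of \(V\). If \(V'\) extends to a smooth projective \(\OO_v\)-scheme, then its splitting field is unramified above \(v\).

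\textbf{\eqref{part:Eight}:} The surface \(V\) is the Weil restriction of a conic \(Q\) over the quadratic splitting field \(E\). Let \(h_1,h_2\) be the classes of the two rulings, numbered so that \(\alpha:=\partial h_1\in\Am(E)\) is the class of \(Q\). Since \(Q(E)=V(F)=\emptyset\), the class \(\alpha\) has order \(2\).

Suppose that \(v\) ramifies in \(E\) and is Amitsur-unramified. Then \(E^v=F\), so \(\alpha\) is the restriction of a class in \(\Am(F)\). In particular \(\alpha\) is Galois invariant, so \(\partial h_2=\alpha\). The group \(\Am(F)\) is generated by \(\partial(h_1+h_2)\), which restricts to \(2\alpha=0\). Hence \(\alpha=0\), a contradiction.

\textbf{\eqref{part:Six}:} As the Picard rank is \(1\), both \(E_2\) and \(E_3\) are fields. Also \((\Pic\overline V)^{G_F}=\Z K_V\), so \(\Am(F)=0\). If \(v\) ramifies in \(E_l\), then \(E_l^v=F\). It is thus enough to show that \(\Am(E_2)\) or \(\Am(E_3)\) is nonzero. This is well known (cf.~\cite{Blu10}), and we recall why.

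If \(\Am(E_2)=0\), then \(V_{E_2}\) contracts to \(\PP^2\). If \(\Am(E_3)=0\), then each pencil of conics has base \(\PP^1\) over its field of definition. The two pencils other than the one defined by \(E_3\) then map \(V_{E_3}\) birationally to a Weil restriction of \(\PP^1\) along a quadratic \'etale algebra. So if both groups vanish, then \(V\) is rational over \(E_2\) and over \(E_3\). The complement of the six lines in \(V\) is a torsor under a torus, and it is then split by extensions of degrees \(2\) and \(3\). So it is trivial, and \(V\) is rational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dP}]
If \(V\) is rational, then so is \(X\), and the description of this case is Theorem~\ref{thm:Isk}(2). Suppose that \(V\) is irrational. The degree \(K_V^2\) is not \(5\), and it is not \(7\) since the Picard rank is \(1\). It is not \(9\), since the zero divisor on a rational variety is not \(\eps\)-large. By Proposition~\ref{prop:Bad}, all the components of one of the discriminants are bad. The divisor \(-3K_V\) is very ample of degree at most \(81\), so Theorem~\ref{thm:Main} shows that \(X\) is irrational.

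If \(K_V^2\in\{6,8\}\), these components are Amitsur-ramified. The groups \(\Am(E)\) do not change when \(V\) is replaced by \(V\times\PP^m\). So the components are bad for \(X\times\PP^m\to B\), whose generic fiber has degree bounded in terms of \(m\). Theorem~\ref{thm:Main} shows that \(X\times\PP^m\) is irrational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Conic}]
Suppose that \(\kk(W)\) is the function field of a smooth projective curve \(C\) of genus \(0\) over \(k(t)\), and that the conic ramifies at \(e\) geometric points of \(C\). Its relatively minimal model over \(C\) is a Mori surface \(V\) over \(k(t)\) with \(K_V^2=8-e\). If \(e=3\), then \(V\) is \(k(t)\)-rational by Theorem~\ref{thm:Isk}(2), so \(X\) is \(k\)-rational.

Conversely, assume that \(X\) is \(k\)-rational. We may take \(W\) smooth and projective with snc ramification curve \(\Delta\), which is its bad divisor. Let \(\eps\leq\frac12\) be the constant of Theorem~\ref{thm:Main} for \(n=3\) and \(d=2\). Then \(K_W+\eps\Delta\) is not pseudoeffective. The \((K_W+\eps\Delta)\)-minimal model program over \(k\) ends with a \(\frac12\)-lc pair \((W',\eps\Delta')\) and a contraction \(W'\to T\), with \(\dim T\leq 1\), on whose fibers \(-(K_{W'}+\eps\Delta')\) is ample. Let \(\Gamma\) be the given geometric component of \(\Delta\). It survives on \(W'\), because the contracted curves are rational.

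If \(T\) is a point, then Theorem~\ref{thm:BAB} gives a very ample \(H\) on \(\overline{W'}\) for which \(\eps\Delta'\cdot H\leq-K_{W'}\cdot H\) is bounded. This bounds the genus of \(\Gamma\), so it is impossible for \(N\) large.

Thus \(T\) is a curve, and \(\kk(T)=k(t)\) by L\"uroth's theorem. Let \(C\) be the generic fiber of \(W'\to T\), and define \(e\) and \(V\) as above. Then \(e<2/\eps\). Vertical curves are rational, so the normalization of \(\Gamma\) covers \(\PP^1_{\overline k}\) with degree at most \(e\). It is nonhyperelliptic, so \(e\geq3\). By Riemann--Hurwitz, this cover has at least \((2N-2)/e\geq\eps(N-1)\) branch points.

Suppose that \(e\geq4\). The splitting field of \(\Pic\overline V\) contains the fields of definition of the singular fibers of \(V\to C\). So it ramifies at all these branch points, and they are bad by Proposition~\ref{prop:Bad}\eqref{part:Low}. The tower \(\kk(X)\supset\kk(W)\supset k(t)\) shows that \(k(t)\) has height at most \(2/\eps\). The base \(k\) has height at most \(3\), because \(X\) is rational. For \(N\) large, Theorem~\ref{thm:Canonical} gives \(k(t)\subset k\), which is absurd. Hence \(e=3\).
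\end{proof}

\section{Contextual results}\label{sec:Context}

\subsection{The bound on the generic fiber}
The constant in Theorem~\ref{thm:Main} must depend on \(d\). Take a complex conic bundle over \(\PP^1\times\PP^1\) ramified along a general curve of bidegree \((3,e)\), with \(e\geq4\). One projection shows that it is rational, as in the proof of Theorem~\ref{thm:Conic}. For the other projection, the generic fiber is a Mori surface with \(K^2=8-e\). By Proposition~\ref{prop:Bad}\eqref{part:Low}, it has at least \(6e-6\) bad points.

\subsection{Relation to the Sarkisov program}
The path in Proposition~\ref{prop:Chain} is the one used by Hacon--McKernan~\cite{HM13} and Shokurov--Choi~\cite{SC11} to factor birational maps into Sarkisov links. The use of Birkar's theorem to show that links of large complexity must preserve a fibration is due to Blanc--Lamy--Zimmermann~\cite{BLZ21}; see also~\cite{BY20} for cubic surface fibrations. Proposition~\ref{prop:Unique} is modeled on Newman's diamond lemma~\cite{New42}.

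What we add is to run the argument on every base of every tower, with the bad divisor as a boundary. Proposition~\ref{prop:Am} lets us pass from one level to the next without knowing the fibers. For this reason we need no description of the Mori fiber space structures on \(V\times\PP^m\).

\subsection{Fibers of higher dimension}
We do not know whether the valuations without good reduction form a ramification datum in all relative dimensions. If they do, then Theorem~\ref{thm:Canonical} gives Theorem~\ref{thm:Main} with this larger set of bad divisors. That would extend its reach to fibers that split no Brauer class, such as quadrics of dimension at least \(3\).

\end{document}
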